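\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{High-order methods for mean curvature flow through singularities and their error bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
High-order error bounds for mean curvature flow of closed surfaces end before the first singularity. We show that singularities need not reduce the order. We consider flows in $\R^3$ with finitely many singularities, each of them spherical or a nondegenerate neckpinch. No convexity or symmetry is assumed. We construct an adaptive algorithm that applies evolving surface finite elements of degree $k\ge2$ and $q$-step BDF methods, $2\le q\le5$, on overlapping patches, and that changes the topology by a majority rule on a small lattice. Up to powers of $|\log h|$, its error is of order $h^k+\tau^q$ until the surface vanishes, and its cost is that of one computation for a smooth flow. The computed surfaces have the correct topology and decreasing area, and the singular times are found with the same accuracy. For analytic initial surfaces, a spectral version reaches accuracy $\eps$ with a number of operations that is polynomial in $\log(1/\eps)$.
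\end{abstract}

\tableofcontents

\section{Introduction}

Every closed surface that moves by mean curvature becomes singular in finite time. Necks pinch, components shrink to points, and the flow continues with a different topology. Since Dziuk's algorithm \cite{Dz}, a substantial convergence theory has been built for finite element methods (FEMs) that move the nodes of a surface mesh. It includes:
\begin{itemize}
\item The first error bounds for closed surfaces, of order $h^k+\tau^q$, by Kov\'acs, Li and Lubich \cite{KLL19}.
\item Error bounds for Dziuk's scheme with elements of higher degree \cite{BL}.
\item Error bounds for methods with tangential motion of minimal-deformation-rate type \cite{HL,HLT}, DeTurck type \cite{DS} and Barrett--Garcke--N\"urnberg type \cite{Li}.
\item Error bounds of order $h^k+\tau^q$ for area-decreasing Lagrange-multiplier methods \cite{KLL26}, which are the starting point of the present work.
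\end{itemize}
All these results require a smooth solution. Their constants blow up at the first singular time, and they give no information after it. For later times, the available results are much weaker:
\begin{itemize}
\item Nochetto and Verdi \cite{NV} obtained a rate past singularities for a phase-field FEM. It is linear in the interface width, which amounts to order $1/2$ in the mesh size.
\item Deckelnick \cite{De} proved a low algebraic rate for a monotone difference scheme for the level set equation.
\item Threshold dynamics \cite{MBO} converges to the level set flow \cite{IPS}, but it is only of first order even for smooth flows \cite{Is}.
\item Flows with surgery converge to the level set flow \cite{La,Ha}. Kov\'acs \cite{Kov} combined surgery with the method of \cite{KLL19} and tested the resulting algorithm, without an error analysis across the surgeries.
\end{itemize}
To our knowledge, no method has been shown to keep a high order of convergence across a singularity.

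In this paper we prove that the full order $h^k+\tau^q$ can be kept for the entire lifespan of the flow, with only logarithmic losses in accuracy and in cost (Theorem~\ref{thm:fem}). We assume that the singularities are spherical or nondegenerate neckpinches, which are the generic types; see Section~\ref{sec:cont}. The algorithm is not told where or when they occur. The construction applies to any method for smooth flows that has uniform error bounds. With a spectral method it converges exponentially in a power of the work (Theorem~\ref{thm:spec}).

The proof rests on three observations. First, errors near a singularity should be measured as shifts in time. In this measure they add up, and the curvature does not amplify them. This is a quantitative form of the idea behind the nonfattening theorem of Hershkovits and White \cite{HW}. Second, blending overlapping patches with nonnegative weights does not increase this error. If each patch is recomputed from an earlier time that matches its own size, parabolic smoothing restores its regularity, and so repeated remeshing loses neither constants nor derivatives. Third, a nondegenerate singularity is resolved down to the scale $\eps^{1/2}$ by polylogarithmically many patches. At that scale a crude monotone scheme can change the topology at polylogarithmic cost. Geometric refinement towards point singularities is familiar from the $hp$-FEM \cite{GB}, and blended implicit surfaces are familiar from surface reconstruction \cite{Oh}.

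The results concern the attainable order and complexity. The powers of the logarithm are large and have not been optimized, and we report no computations. Degenerate neckpinches are not covered. The decrease of the area follows from the error bounds for small $h$, whereas in \cite{KLL26} it is enforced by the scheme.

Section~\ref{sec:cont} describes the class of flows. Section~\ref{sec:fem} recalls the evolving FEM and applies it to a local problem. Section~\ref{sec:alg} presents the algorithm and states the two theorems, which are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

\section{Continuous formulation through singularities}\label{sec:cont}

Let $\Gamma^0\subset\R^3$ be a smooth closed embedded surface, and let $K(t)$ be the level set flow \cite{CGG,ES} of the compact region that it bounds. Let $\mathcal M$ be the boundary of $\{(x,t):x\in K(t)\}$ in $\R^3\times[0,\infty)$, with time slices $\Gamma(t)$. A point of $\mathcal M$ is \emph{regular} if near it $K(t)$ is a smoothly moving smooth domain. There the velocity is $-H\nu$, with the outer normal $\nu$ and the mean curvature $H$. All other points of $\mathcal M$ are \emph{singular}. A time is regular if $\Gamma(t)$ contains no singular point.

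\begin{assumption}\label{ass}
There are finitely many singular points. At each singular point $(x_*,T)$, the parabolic rescalings of $K(t)$, or of its complement, converge smoothly with multiplicity one to a shrinking round ball or solid cylinder. In the cylindrical case the neckpinch is nondegenerate: in coordinates $(x',z)\in\R^2\times\R$ along the axis, the surface $\lambda^{-1}(\Gamma(T-\lambda^2)-x_*)$ is given on compact sets by $|x'|=R_\lambda(x'/|x'|,z)$, where
\begin{equation}\label{nondeg}
|\log\lambda|\,(R_\lambda-\sqrt2)\to c_*(z^2-2)\quad\text{in } C^1_{\rm loc}\text{ as }\lambda\to0,\qquad c_*>0 .
\end{equation}
\end{assumption}

We denote the distinct singular times by $T_1<\dots<T_J$. The last one is the extinction time.

For an open and dense set of initial surfaces, all singularities are spherical or cylindrical \cite{BK}. Condition \eqref{nondeg} is the normal form of a nondegenerate neckpinch \cite{AV,SX1}. For its stability and genericity see \cite{SX2,Sz}, and for the finiteness of the singular set of generic flows see \cite{DHS}. These results motivate Assumption~\ref{ass} but are not used in the proofs.

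We do use the mean convex neighbourhood theorem of Choi, Haslhofer and Hershkovits \cite[Theorem~1.7]{CHH}. At a spherical or cylindrical singular point it gives the following.
\begin{itemize}
\item[(M1)] In a space-time neighbourhood of the point, the side of $\Gamma(t)$ that converges to the ball or cylinder shrinks strictly: its closure at a later time lies in its interior at any earlier time.
\item[(M2)] Every nonflat blow-up limit along points tending to the singular point is a shrinking sphere, a shrinking cylinder, a bowl soliton or an ancient oval. In particular, its mean curvature vanishes nowhere.
\end{itemize}
Moreover, the flow does not fatten, and the inner and outer flows agree \cite{CHH,HW}.

\section{Evolving FEM for smooth flows: method of \cite{KLL19}}\label{sec:fem}

The method of \cite{KLL19} discretizes the following system for the flow map $X$, the normal and the mean curvature:
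\[
\partial_tX=-(H\nu)\circ X,\qquad
\partial^\bullet\nu=\Delta_\Gamma\nu+|\nabla_\Gamma\nu|^2\nu,\qquad
\partial^\bullet H=\Delta_\Gamma H+|\nabla_\Gamma\nu|^2H .
\]
It uses evolving finite elements of degree $k\ge2$ on a quasi-uniform mesh and the linearly implicit $q$-step BDF method, $2\le q\le5$. Suppose that the flow of a closed surface is sufficiently regular on a fixed time interval, that $\tau\le c_0h$ with $h$ sufficiently small, and that the starting values are sufficiently accurate. Then the lifted computed positions satisfy \cite[Theorem~6.1]{KLL19}
\begin{equation}\label{kll}
\|(x_h^n)^{\rm lift}-\mathrm{id}\|_{H^1}\le C(h^k+\tau^q).
\end{equation}
The constants depend on the solution only through bounds for finitely many derivatives and for the nondegeneracy of the flow map. The area-decreasing method of \cite{KLL26} satisfies the same bound and can be used in its place.

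We apply the FEM only to a local problem of unit size. Let $\eps>0$ be a tolerance and put
\[
L=\log(1/\eps).
\]
Throughout, $\eps$ is sufficiently small, and $c,C$ are positive constants independent of $\eps$. We write $A\simeq B$ for $cB\le A\le CB$. The \emph{local problem} is the graphical mean curvature flow
\begin{equation}\label{local}
\partial_tf=\mathsf a(\nabla f):\nabla^2f,\qquad \mathsf a(v)=I-\frac{v\otimes v}{1+|v|^2},\qquad f(\cdot,0)=f_0 ,
\end{equation}
with $2\pi$-periodic boundary conditions. Here $f_0$ is smooth and supported in $(-3,3)^2$. The solution is smooth for all times \cite{EH}, and $|f|\le\max|f_0|$. For a fixed integer $m\ge4$ we consider data $f_0$ and final times $\theta$ with
\begin{equation}\label{data}
\|f_0\|_{C^m}\le L^{-1/2},\qquad L^{-10}\le\theta\le L^{-2}.
\end{equation}
A \emph{local solver} returns a function $\tilde f$ with
\begin{equation}\label{solver}
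|\tilde f-f(\cdot,\theta)|\le L\eps\quad\text{on }[-1,1]^2 .
\end{equation}

\begin{lemma}[Localization]\label{lem:loc}
Let $\theta\le L^{-2}$. On $[-2,2]^2\times[0,\theta]$, let $f_1$ be a solution and $f_2$ a supersolution of the equation in \eqref{local}, with $|f_1|,|f_2|,|\nabla^2f_2|\le1$. If $f_1\le f_2$ at $t=0$, then $f_1\le f_2+C\eps^2$ on $[-1,1]^2\times[0,\theta]$. The analogous statement holds for subsolutions.
\end{lemma}

\begin{proof}
The difference $w=f_1-f_2$ satisfies $\partial_tw-\mathsf a(\nabla f_1):\nabla^2w\le C|\nabla w|$. Since $0\le\mathsf a\le I$, the function
\[
2\sum_{i=1,2}\sum_\pm\exp\bigl(2L(\pm\xi_i-2)+8L^2t\bigr)
\]
satisfies the opposite strict inequality. It dominates $w$ on the parabolic boundary, and hence everywhere. On $[-1,1]^2$ it is at most $8e^{8-2L}$.
\end{proof}

\begin{proposition}[The FEM as a local solver]\label{prop:fem}
Let $\tau\le c_0h$ and $\eps=h^k+\tau^q$. For a suitable $m=m(k,q)$, one run of the FEM with $O(h^{-2})$ nodes and at most $1/\tau$ steps yields \eqref{solver} for all data \eqref{data}.
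\end{proposition}

\begin{proof}
Fix a smooth closed surface that contains $[-4,4]^2\times\{0\}$, together with quasi-uniform meshes on it. Replace the flat square by the graph of $f_0$, and move the nodes accordingly. If $m$ is large, the resulting surfaces have smooth flows on a common time interval, with uniform bounds for the derivatives needed in \eqref{kll}.

Note that $L\simeq|\log h|$ and $\tau\ll\theta$. Run the FEM up to time $\theta$ with step size $\theta/\lceil\theta/\tau\rceil$. Starting values with nodal errors $O(\tau^{q+1})$ come from the Taylor expansion at $t=0$, whose coefficients are determined by derivatives of the initial surface.

By \eqref{kll}, the discrete Sobolev inequality and an inverse estimate, the position error is $O(L^{1/2}\eps)$ in $L^\infty$ and $O(h)$ in $W^{1,\infty}$. The part of the computed surface near $[-1,1]^2\times\{0\}$ is therefore a graph, which we take as $\tilde f$. By Lemma~\ref{lem:loc}, the exact closed flow differs there from the periodic solution by $O(\eps^2)$.
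\end{proof}

\section{Fully discrete methods through singularities}\label{sec:alg}

\subsection{Representation of the computed surfaces}

Fix an even cut-off function $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. We build it from $e^{-1/x}$ in the usual way, so that $|\chi^{(i)}|\le C^{i+1}(i!)^2$.

A \emph{patch} $(y,s,\varphi)$ consists of a centre $y\in\R^3$, a size $s>0$, and a polynomial $\varphi$ of degree $p=\lceil L^7\rceil$ in each variable on the cube $Q=y+s[-\frac12,\frac12]^3$. We write $I_Q$ for tensor Chebyshev interpolation of this degree. Its Lebesgue constant is $O(\log^3p)$, and hence at most $L$. The \emph{blend} of finitely many patches is the set
\begin{equation}\label{blend}
\Bigl\{x\in\bigcup B(y,s/4):\ \Phi(x)=0\Bigr\},\qquad
\Phi(x)=\sum\chi\bigl(8|x-y|/s\bigr)\,\varphi(x),
\end{equation}
where the union and the sum run over the patches.

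\subsection{The algorithm}

Fix an integer $\beta\ge16$ and put
\[
\rho_j=\eps^{1/2}L^{2\beta(j+1)},\qquad j=0,1,\dots
\]
Start from $\Gamma^0$ at $t_0=0$. Suppose that surfaces $\Gamma^0,\dots,\Gamma^n$ at times $t_0<\dots<t_n$ are known, and that $j$ of the steps so far were singular in the sense of (2) below. Write $\rho=\rho_{j+1}$. If $\Gamma^n$ is empty, stop. Otherwise proceed as follows.

\medskip\noindent
(1) \emph{Centres.} For $y\in\Gamma^n$ let $s(y)=L^{-1}(1+|H_{\Gamma^n}(y)|)^{-1}$. Choose centres $y\in\Gamma^n$ such that the balls $B(y,s(y)/10)$ cover $\Gamma^n$ and the balls $B(y,s(y)/100)$ are disjoint. Let $s_n$ be the smallest value of $s$ at a centre.

\medskip\noindent
(2) \emph{Step size.} The step is \emph{singular} if $s_n\le\rho$ and no singular step has ended in $(t_n-1/L,t_n]$. Otherwise it is \emph{regular}. Put $t_{n+1}=t_n+\Delta_n$, where
\[
\Delta_n=s_n^2L^{-3}\quad\text{(regular step)},\qquad \Delta_n=\rho^2L^6\quad\text{(singular step)}.
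\]

\noindent
(3) \emph{Local problems.} A centre $y$, with $s=s(y)$, is \emph{active} if $s^2\ge L^2\Delta_n$. In a regular step all centres are active. For an active centre, let $t_l$ be the earliest time level with
\[
t_l\ge t_{n+1}-s^2L^{-2}.
\]
Use Cartesian coordinates $\xi=(\xi',\xi_3)$ with origin $y$, unit of length $s$, and third axis along the outer normal of $\Gamma^n$ at $y$. Write $\Gamma^l$ in $(-3,3)^2\times(-1,1)$ as the graph of a function $g$. Apply the local solver with
\[
f_0=\chi(\xi_1)\chi(\xi_2)\,g,\qquad \theta=(t_{n+1}-t_l)/s^2 .
\]
This gives the patch $(y,s,\varphi)$ with $\varphi=I_Q\bigl[s(\tilde f(\xi')-\xi_3)\bigr]$.

\medskip\noindent
(4) \emph{Change of topology, in singular steps only.} Let $G$ be the union of the balls of radius $\rho L^7$ around the inactive centres. Put
\[
N=\lceil L^{12\beta+6}\rceil,\qquad \hat\tau=\Delta_n/N,\qquad \sigma=(8\hat\tau)^{1/2},\qquad \hat h=\rho L^{-22\beta}.
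\]
Give a point of $\hat h\Z^3$ the label $1$ if it lies in the region bounded by $\Gamma^n$, and $0$ otherwise. Repeat $N$ times: every lattice point takes the label of the majority of the lattice points within distance $\sigma$. Their number is odd, so there are no ties. Only the final labels within distance $20\rho$ of $G$ are needed, so this is a finite computation. With the sets $Z_0,Z_1$ of points with final labels $0,1$, let
\[
\tilde d(x)=\min\{\dist(x,Z_0),10\rho\}-\min\{\dist(x,Z_1),10\rho\}.
\]
Every $y\in G\cap\frac{\rho}{10}\Z^3$ with $|\tilde d(y)|\le\rho$ gives the patch $(y,\rho,I_Q\tilde d)$.

\medskip\noindent
(5) \emph{Blending.} Let $\Gamma^{n+1}$ be the blend of the patches from (3) and (4).

\medskip
To obtain output at a prescribed time $t$ inside a regular step, carry out (3) and (5) with $t$ in place of $t_{n+1}$. This output is not used in later steps.

\subsection{Error bounds}

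We count operations on real numbers and disregard rounding. Elementary functions and local parametrizations of $\Gamma^0$ can be evaluated at unit cost. Intersections of a line with a local graph are computed to working precision, at the cost of a power of $L$.

\begin{theorem}[Error of the evolving FEM through singularities]\label{thm:fem}
Let $k\ge2$, $2\le q\le5$ and $c_0>0$. There are numbers $\beta$ and $\gamma$, depending only on $k$ and $q$, with the following property. For every flow that satisfies Assumption~\ref{ass} there is $h_0>0$ such that, for $h\le h_0$ and $\tau\le c_0h$, the algorithm with $\eps=h^k+\tau^q$ and the finite element solver of Proposition~\ref{prop:fem} is well defined and terminates. Moreover, with
\[
\delta=\eps\,L^{4\beta(J+1)+6}\ \simeq\ (h^k+\tau^q)\,|\log h|^{4\beta(J+1)+6},
\]
the following hold.
\begin{itemize}
\item[(a)] Every $t_n$ is a regular time. The surface $\Gamma^n$ is an embedded normal graph $\{x+e^n(x)\nu(x):x\in\Gamma(t_n)\}$, and
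\begin{equation}\label{mainerr}
|e^n|\le\delta\,(1+|H|)\quad\text{on }\Gamma(t_n).
\end{equation}
The same holds for the output at any fixed regular time $t\in(0,T_J)$, once $h$ is sufficiently small.
\item[(b)] There are exactly $J$ singular steps. The $j$th contains $T_j$ and has length at most $\delta$.
\item[(c)] The area of $\Gamma^n$ decreases strictly in every step.
\item[(d)] At most $L^{16}$ local problems are solved. The total work is at most $L^\gamma$ times the work of one run of the FEM with $O(h^{-2})$ nodes and $1/\tau$ steps.
\end{itemize}
\end{theorem}

At every fixed regular time, before or after any number of singularities, the Hausdorff error is thus $O(\delta)$. The weight $1+|H|$ in \eqref{mainerr} reflects the conditioning of the problem: a change of the initial radius of a sphere by $\delta$ changes its later radius by about $\delta|H|$.

\begin{theorem}[Exponential convergence through singularities]\label{thm:spec}
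There are absolute constants $\beta$ and $\gamma$ with the following property. Let $\Gamma^0$ be real-analytic, and let its flow satisfy Assumption~\ref{ass}. For all sufficiently small $\eps$, the algorithm with the spectral solver of Section~\ref{sec:proof2} satisfies (a)--(c) of Theorem~\ref{thm:fem} with $\delta=\eps L^{4\beta(J+1)+6}$, and it uses at most $(\log(1/\eps))^\gamma$ operations. In particular, for large $W$, a budget of $W$ operations gives $\delta\le\exp(-\frac12W^{1/\gamma})$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:fem}}\label{sec:proof1}

The proof uses only the property \eqref{solver} of the local solver. Constants may depend on the flow and on $m$ and $\beta$. Exponents denoted by $c_m$ depend only on $m$.

\subsection{Preparations}

\subsubsection{The arrival time}

Translate a singular point to $(0,0)$. By (M1), there is a continuous function $u$ near $0$ such that locally $\Gamma(t)=\{u=t\}$.

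Take regular points tending to $(0,0)$, and blow up at their regularity scale. This is the largest scale on which the flow is a single smooth graph, with curvature bounded by the inverse scale, in a parabolic neighbourhood of the point. By the local regularity theorem the limits are not flat. By (M2), the regularity scale is therefore comparable to $1/|H|$; cf.~\cite[Corollary~1.18]{CHHW}. Hence $u$ is smooth for $x\ne0$, the function $r=|\nabla u|=1/|H|$ tends to zero at $0$, and
\begin{equation}\label{arrival}
P:\nabla^2u=-1,\qquad |\nabla^iu|\le C_i\,r^{2-i}\quad(i\ge1).
\end{equation}
Here $P$ is the orthogonal projection onto $(\nabla u)^\perp$. In particular $u\in C^{1,1}$. The functions $\lambda^{-2}u(\lambda\,\cdot)$ are precompact in $C^1_{\rm loc}$, and their limit is determined by the shrinking ball or cylinder. Thus
\begin{equation}\label{expansion}
u=u_0+o(|x|^2),\qquad \nabla u=\nabla u_0+o(|x|),\qquad u_0=-\tfrac14|x|^2\ \text{ or }\ u_0=-\tfrac12|x'|^2 .
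\end{equation}

\subsubsection{A curvature bound at nondegenerate singularities}

The next lemma is the only place where \eqref{nondeg} is used. It is a quantitative form of the isolatedness of nondegenerate neckpinches \cite{SX1,SWX}. We give a proof, since we need the bound both before and after the singular time.

\begin{lemma}[Curvature bound]\label{lem:curv}
Let $\omega(\lambda)=\lambda/|\log\lambda|$. Then $r(x)\ge c\,\omega(|x|)$ near $0$.
\end{lemma}

\begin{proof}
In the spherical case this follows from \eqref{expansion}. In the cylindrical case we estimate $w=\partial_zu$. We write $\zeta=z/\lambda$. By \eqref{nondeg} and \eqref{expansion},
\begin{equation}\label{wneck}
w=\omega(\lambda)\bigl(2\sqrt2\,c_*\zeta+o(1)\bigr)\quad\text{on }\{u=-\lambda^2\},\ \text{ uniformly for bounded }\zeta .
\end{equation}

(a) \emph{A maximum principle.} The linearization of \eqref{arrival} is
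\[
\mathcal L\psi=-P:\nabla^2\psi+b\cdot\nabla\psi,\qquad b=2r^{-2}P\,\nabla^2u\,\nabla u .
\]
Differentiating \eqref{arrival} gives $\mathcal L\partial_iu=0$. Furthermore,
\[
\mathcal Lu=1,\qquad \mathcal Lr=-\frac{|P\nabla^2uP|^2}{r}\le-\frac1{2r},\qquad |\mathcal Lz|\le\frac Cr .
\]
For large $C_0$, the Lipschitz functions $\pm z-C_0r$ are therefore supersolutions. Since $P\nabla u=0$, there is $C_1$ such that, for all $\lambda>0$ and $\zeta_0\in\R$,
\[
E=\cosh(\zeta-\zeta_0)\,\exp\bigl(-C_0r/\lambda+C_1u/\lambda^2\bigr)\quad\text{satisfies}\quad\mathcal LE>0\ \text{ for }x\ne0 .
\]
Let $D_\lambda=\{|x|\le d_0,\ |u|\le\lambda^2\}$. By \eqref{expansion} we can fix $d_0$ so small that $r\le2\lambda+|z|/(4C_0)$ and $|x|\le2\lambda+2|z|$ in $D_\lambda$. Then, in $D_\lambda$,
\begin{equation}\label{Ebounds}
c\,e^{|\zeta-\zeta_0|-|\zeta|/4}\le E\le Ce^{|\zeta-\zeta_0|},\qquad \omega(|x|)\le C(1+|\zeta|)^2\omega(\lambda).
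\end{equation}

For $\mu>0$, the function $\psi=\pm w-\mu E$ attains its maximum over $D_\lambda$ on the \emph{parabolic boundary}, where $u=-\lambda^2$ or $|x|=d_0$. Indeed, at any other maximum point $x\neq0$ we would have $\nabla\psi=\alpha\nabla u$ with $\alpha\ge0$, and $P\nabla^2(\psi-\alpha u)P\le0$. This gives $\mathcal L\psi\ge\alpha\ge0$, contradicting $\mathcal L\psi<0$. The origin is not a maximum point either: in the plane $z=0$ we have $w=o(|x'|)$, while $E$ decreases linearly in $|x'|$.

(b) \emph{The upper bound $|w|\le C\omega(|x|)$.} For $\iota>0$ let $S$ be the maximum of $|w|/(\omega(|x|)+\iota)$ over $|x|\le d_0$. Let it be attained at $x_0\neq0$, and put $\lambda=|x_0|$ and $\zeta_0=0$. We must bound $S$ independently of $\iota$, and we may assume that $\lambda$ is small. Then $x_0\in D_\lambda$. On the parabolic boundary we use \eqref{wneck} for $|\zeta|\le M$ and \eqref{Ebounds} for $|\zeta|\ge M$. This gives
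\[
|w|\le C_M\,\omega(\lambda)+CM^2e^{-3M/4}S\,(\omega(\lambda)+\iota)\,E .
\]
By (a) the same inequality holds at $x_0$, where $E\le C$. For a large fixed $M$ we obtain $S\le C_M+S/2$. Now let $\iota\to0$.

(c) \emph{The lower bound.} Let $M$ be large and fixed, and let $x_0=(x_0',z_0)$ be close to $0$. If $|x_0'|\ge|z_0|/M$, then $r(x_0)\ge c|x_0|$ by \eqref{expansion}. Otherwise assume by symmetry that $z_0>0$, and take $\lambda=z_0/M$ and $\zeta_0=M$. Then $x_0\in D_\lambda$.

On the parabolic boundary, \eqref{wneck} gives $w\ge\omega(\lambda)$ where $|\zeta-M|\le M/2$. Elsewhere $|\zeta|\le3|\zeta-M|$, so that $E\ge ce^{|\zeta-M|/4}$. With (b) and \eqref{Ebounds} we find on the whole parabolic boundary
\[
\omega(\lambda)-w\le CM^2e^{-M/8}\,\omega(\lambda)\,E ,
\]
with $C$ independent of $M$. By (a) this holds at $x_0$, where $E\le C$. For large $M$ we conclude that $r(x_0)\ge w(x_0)\ge\omega(\lambda)/2\ge c\,\omega(|x_0|)$.
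\end{proof}

\subsubsection{A defining function and barriers}

Near each singular point take the function $\pm(u(x)-t)$. Near the regular part of $\mathcal M$ take the signed distance to $\Gamma(t)$. Choose the signs to be positive inside $K(t)$, and join these functions by a smooth partition of unity. We obtain a function $U$ with zero set $\mathcal M$ that equals $\pm(u(x)-t)$ in a neighbourhood of each singular point. We extend it continuously, keeping its sign, so that it is bounded away from zero outside any neighbourhood of $\mathcal M$.

All estimates below refer to a fixed small neighbourhood $\{|U|\le\bar a\}$ of $\mathcal M$. Let $r=|\nabla U|$, with the spatial gradient, and let $P$ project onto $(\nabla U)^\perp$. Outside the neighbourhoods of the singular points, $U$ is smooth and $r\ge c$. Hence $r$ is Lipschitz continuous, $r^{-1}\simeq1+|H|$ on the regular part of $\mathcal M$, and where $r>0$,
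\begin{equation}\label{Ubounds}
|\partial_t^l\nabla^iU|\le C_{i,l}\,r^{2-2l-i}\quad(i+l\ge1),\qquad |\partial_tU-P:\nabla^2U|\le\Lambda|U| .
\end{equation}
For the last bound, note that its left-hand side vanishes identically near the singular points. Elsewhere $\partial_tU-P:\nabla^2U$ is smooth and vanishes on $\mathcal M$. Put
\[
F=e^{-\Lambda t}U .
\]
By \eqref{Ubounds}, for small $a\ge0$ and wherever $r>0$, the outer normal velocity $V$ of the level sets of $F$ satisfies
\begin{equation}\label{barrier}
V\le-H\ \text{ on }\{F=a\},\qquad V\ge-H\ \text{ on }\{F=-a\}.
\end{equation}
We measure errors by the size of $|F|$.

Let $r_*(t)=\min_{\Gamma(t)}r$. Lemma~\ref{lem:curv} gives, near a singular point $(x_*,T)$,
\begin{equation}\label{rlow}
|u(x)-T|^{1/2}\le C|x-x_*|\le C(Lr+\eps),\qquad r\le C|x-x_*| .
\end{equation}
In particular,
\begin{equation}\label{rtime}
\dist\bigl(t,\{T_1,\dots,T_J\}\bigr)^{1/2}\le C\bigl(Lr_*(t)+\eps\bigr).
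\end{equation}
Along the normal trajectories of the flow, the speed and $|dr/dt|$ are at most $C/r$. Therefore the flow stays smooth, and $r_*$ changes at most by a factor $2$, within a time $c\,r_*(t)^2$ of a regular time $t$.

\subsubsection{Close surfaces and accurate patches}

A surface is \emph{$a$-close} at a regular time $t$ if it lies in $\{|F(\cdot,t)|\le a\}$ and is a smooth normal graph over $\Gamma(t)$ of a function $e$ with
\begin{equation}\label{close}
|\nabla_\Gamma^ie|\le L^{-1}r^{1-i},\qquad0\le i\le m .
\end{equation}
By \eqref{Ubounds}, $\Gamma(t)$ has an embedded tubular neighbourhood of width $cr$, in which $F$ is monotone along the normals with slope $\simeq r$. An $a$-close surface is therefore embedded and satisfies $|e|\le Ca/r$. The region that it bounds contains $\{F>a\}$ and is disjoint from $\{F<-a\}$.

If $\Gamma^n$ is $a$-close, then $s(y)\simeq r(y,t_n)/L$, and $s$ varies at most by a factor $2$ on $\Gamma^n\cap B(y,s(y))$. The centres in step (1) can then be chosen greedily from a fine sample of $\Gamma^n$: keep a point unless it lies within $s(y)/20$ of a point $y$ already kept. Moreover, $s_n\simeq r_*(t_n)/L$.

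A patch $(y,s,\varphi)$ is \emph{$a$-accurate} at time $t$ if the following hold on its cube $Q$.
\begin{itemize}
\item[(P1)] $|U|\le\bar a/2$, \ $L^{-8}\le s/r\le C/L$, \ and $a\le CL^{-\beta}r^2$.
\item[(P2)] $|\varphi-\varphi^*|\le sL^{-\beta/2}$ for a smooth function $\varphi^*$ that has the same sign and zero set as $F(\cdot,t)$, with $|\nabla\varphi^*|\ge1$ and $|\nabla^i\varphi^*|\le C_is^{1-i}$ for $i\ge0$.
\item[(P3)] $\varphi$ has the sign of $F(\cdot,t)$ wherever $|F(\cdot,t)|>a$.
\end{itemize}

\subsection{Stability estimate for the local problems}

We first record the smoothing property of \eqref{local}, using the method of Foias and Temam \cite{FT}. For periodic functions let
\[
\|g\|_{i,\mu}=\sum_{\kappa\in\Z^2}|\kappa|^ie^{\mu|\kappa|}|\hat g_\kappa| .
\]
Write \eqref{local} as $\partial_tf=\Delta f+\mathcal N(f)$, with
\begin{equation}\label{series}
\mathcal N(f)=-\nabla^2f(\nabla f,\nabla f)\sum_{i\ge0}(-|\nabla f|^2)^i .
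\end{equation}
The norm $\|\cdot\|_{0,\mu}$ is submultiplicative, $\|\cdot\|_{1,\mu}$ obeys the product rule, and $\|f\|_{2,\mu}^2\le\|f\|_{1,\mu}\|f\|_{3,\mu}$. Hence there is an absolute constant $\alpha_0\in(0,\frac18)$ such that
\begin{equation}\label{wiener}
\|\mathcal N(f)\|_{1,\mu}\le C\|f\|_{1,\mu}^2\|f\|_{3,\mu}\le\tfrac12\|f\|_{3,\mu}\qquad\text{if }\|f\|_{1,\mu}\le\alpha_0 .
\end{equation}
Take $\mu(t)=t/\sqrt\theta$ and use $\mu'|\kappa|\le\frac12|\kappa|^2+\frac1{2\theta}$. As long as $\|f\|_{1,\mu(t)}\le\alpha_0$, its logarithmic derivative is then at most $1/(2\theta)$. To justify the computation, truncate $|\kappa|$ in the exponent and pass to the limit. For data \eqref{data} we obtain
\begin{equation}\label{analytic}
\|f(\cdot,\theta)\|_{1,\sqrt\theta}\le2\|f_0\|_{1,0}\le CL^{-1/2}.
\end{equation}

\begin{lemma}[Patches from the local problems]\label{lem:patch}
Let $y$ be an active centre. Assume that $\Gamma^l$ and $\Gamma^n$ are $a$-close at $t_l$ and $t_n$, and that $\theta\ge L^{-10}$. There is a constant $C_2$ such that, if $a'=a+C_2L\eps$ satisfies $a'\le CL^{-\beta}r(y,t_n)^2$, then step (3) is well defined, its data satisfy \eqref{data}, and the resulting patch is $a'$-accurate at $t_{n+1}$.
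\end{lemma}

\begin{proof}
For $|x-y|\le10s$ and $|t-t_n|\le s^2L^{-2}$ we have $r\simeq Ls$ and $|U|\le C/L$. This gives (P1). Use the coordinates $\xi$ and the time variable $(t-t_l)/s^2$. By \eqref{Ubounds} and \eqref{close}, the sets $\{F=a\}$, $\{F=0\}$ and $\{F=-a\}$ are graphs of functions $f^-\le f^*\le f^+$. These functions and their derivatives of any fixed order are $O(1/L)$, and
\[
f^+-f^-\le Ca/(rs)\le CL^{1-\beta}.
\]
Likewise, $\Gamma^l$ is the graph of a function $g$ with $\|g\|_{C^m}\le C/L$, which lies between $f^-$ and $f^+$ at time $0$. So \eqref{data} holds.

By \eqref{barrier}, $f^-$ is a subsolution and $f^+$ is a supersolution. Since $f_0=g$ on $[-2,2]^2$, Lemma~\ref{lem:loc} gives
\begin{equation}\label{trap}
f^--C\eps^2\le f\le f^++C\eps^2\quad\text{on }[-1,1]^2\times[0,\theta].
\end{equation}
By \eqref{analytic}, $f(\cdot,\theta)$ is holomorphic and bounded in a complex strip of width $L^{-5}$. Its Chebyshev interpolation error of degree $p\ge L^7$ is therefore $O(e^{-cL^2})$. The cube $Q$ lies in $\{|\xi|<1\}$, so \eqref{solver} and the bound for the Lebesgue constant yield
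\begin{equation}\label{phierr}
\bigl|\varphi-s\bigl(f(\xi',\theta)-\xi_3\bigr)\bigr|\le2L^2\eps s\le2L\eps\quad\text{on }Q .
\end{equation}
Now (P2) follows from \eqref{trap} and \eqref{phierr}, with $\varphi^*=s(f^*(\xi',\theta)-\xi_3)$. Since $|\nabla F|\le C$, a point of $Q$ with $F>a+C_2L\eps$ lies below the graph of $f^-$ by at least $C_2L\eps/C$, in the original units. For large $C_2$, the same two estimates give $\varphi>0$ there. The other sign is symmetric, and so (P3) holds.
\end{proof}

\subsection{Stability estimate for the blending}

The point of the next lemma is that the error level $a$ is passed on without any constant factor.

\begin{lemma}[Blending]\label{lem:blend}
Let $\beta$ be sufficiently large, depending only on $m$. Consider at most $L^{22}$ patches that are $a$-accurate at a regular time $t$, and whose balls $B(y,s/8)$ cover $\Gamma(t)$. Then their blend is $a$-close at $t$.
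\end{lemma}

\begin{proof}
By (P2), $|\varphi|\le Cs$ on $Q$. Markov's inequality gives $|\nabla^i\varphi|\le Cs(Cp^2/s)^i$ for all $i$. Interpolating between the orders $0$ and $2m$, we obtain
\[
|\nabla^i(\varphi-\varphi^*)|\le CL^{-\beta/4}s\,(p^2/s)^i,\qquad i\le m .
\]
Let $\Phi^*$ be the sum in \eqref{blend} with each $\varphi$ replaced by $\varphi^*$. By (P1),
\begin{equation}\label{Phi}
|\nabla^i(\Phi-\Phi^*)|\le L^{c_m-\beta/4}r^{1-i}\quad(i\le m),\qquad
|\nabla^i\Phi^*|\le L^{c_m}r^{1-i}\quad(i\le m+1).
\end{equation}
On $\Gamma(t)$ we have $\Phi^*=0$ and $\partial_\nu\Phi^*\le-1$, because all weights are nonnegative and at least one equals $1$.

Consider the tube of points $x+\zeta\nu(x)$ with $x\in\Gamma(t)$ and $|\zeta|\le r(x)L^{-c_m}$, with a larger exponent $c_m$. It lies in $\bigcup B(y,s/4)$. For large $\beta$, \eqref{Phi} shows that $\partial_\zeta\Phi\le-\frac12$ in the tube, and that $\Phi$ changes sign on every normal segment. The zero set of $\Phi$ in the tube is thus a smooth normal graph of a function $e$.

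Now differentiate $\Phi(x+e(x)\nu(x))=0$. In the coordinates $(x,\zeta)$, all purely tangential derivatives of $\Phi^*$ vanish at $\zeta=0$. Induction on $i$, using \eqref{Phi}, gives $|\nabla_\Gamma^ie|\le L^{c_m-\beta/4}r^{1-i}$ for $i\le m$, again with a larger $c_m$. For large $\beta$ this implies \eqref{close}.

Finally, the weights are nonnegative, so by (P3) every point of the blend satisfies $|F|\le a$. By (P1), such a point lies within distance $CL^{-\beta}r$ of $\Gamma(t)$, and hence in the tube.
\end{proof}

\subsection{Stability estimate for the change of topology}

The majority rule is a lattice version of threshold dynamics \cite{MBO,IPS}. We compare it with parallel sets of the exact flow. Such sets are also used in Lauer's analysis of surgery \cite{La}.

\begin{lemma}[Majority rule]\label{lem:vote}
In a singular step, let $\Gamma^n$ be $a$-close with $a\le\rho^2L^{-3\beta}$. Let $(x_*,T)$ be a singular point with $|t_n-T|\le\Delta_n$, and let $x$ be a lattice point with $|x-x_*|\le C\rho L^7$. Then the final label of $x$ is $1$ if $U(x,t_{n+1})\ge\rho^2L^{8-3\beta}$, and it is $0$ if $U(x,t_{n+1})\le-\rho^2L^{8-3\beta}$.
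\end{lemma}

\begin{proof}
Let $x_*=0$. We have $\sigma\simeq\rho L^{-6\beta}$. Only points with $|x|\le CN\sigma\le C\rho L^{6\beta+6}$ matter, and there $U=\pm(u-t)$. The rule is symmetric in the two labels. It therefore suffices to treat the label $1$, for both signs. Put $\eta=\rho L^{-3\beta}$.

(a) \emph{Consistency.} Let $g$ be a function on $B(x_0,\sigma)$ with
\[
c\eta\le r_0:=|\nabla g(x_0)|\le C\rho L^{6\beta+6},\qquad |\nabla^2g|\le C,\qquad |\nabla^3g|\le C/r_0 .
\]
Let $P_0$ project onto $(\nabla g(x_0))^\perp$, and suppose that
\begin{equation}\label{margin}
\mu:=g(x_0)+\hat\tau\,P_0:\nabla^2g(x_0)\ge\tfrac12L^{1-3\beta}\hat\tau .
\end{equation}
We claim that $g\ge0$ at more than half of the lattice points in $B(x_0,\sigma)$.

After lowering $g$ we may assume $\mu\le\hat\tau$. Use coordinates $(\xi',\xi_3)$ centred at $x_0$, with third axis along $\nabla g(x_0)$. Let $q_0(\xi')=g(x_0)+\frac12\nabla^2g(x_0)(\xi',\xi')$, which is $O(\sigma^2)$. By Taylor expansion, $g\ge0$ on the part of the ball where
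\[
\xi_3\ge-q_0(\xi')/r_0+C\sigma^3/r_0^2 .
\]
Since $\hat\tau=\sigma^2/8$, the mean of $q_0$ over the disc $|\xi'|<\sigma$ is $\mu$. The volume of this part thus exceeds half the volume of the ball by at least $\pi\sigma^2(\mu-C\sigma^3/r_0)/r_0$. Counting lattice points changes the volumes by $O(\hat h\sigma^2)$. The claim follows, because $\sigma^3/r_0+\hat hr_0\le CL^{-3\beta}\hat\tau$.

(b) \emph{The barrier.} Let $\bar\eta(x)=\eta\,\chi(|x|/\rho)$ and
\[
\Psi(x,t)=\max_{|v|\le1}U\bigl(x+\bar\eta(x)v,t\bigr)-C_3\eta\rho-L^{1-3\beta}(t-t_n).
\]
The maximum lies between $U(x,t)$ and $U(x,t)+C\eta\rho$. For large $C_3$, lattice points with $\Psi(\cdot,t_n)\ge0$ therefore have the initial label $1$. We show that every vote preserves the implication ``$\Psi\ge0$ $\Rightarrow$ label $1$''. This proves the lemma, since $\Psi\ge U-\rho^2L^{8-3\beta}$ at $t_{n+1}$.

Let $\Psi(x_0,t)\ge0$, and let the maximum be attained at $y_0=x_0+\bar\eta(x_0)v_0$. It suffices to find a function $g$ as in (a) such that $g\ge0$ implies $\Psi(\cdot,t-\hat\tau)\ge0$ on $B(x_0,\sigma)$.

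\emph{Case 1: $r(y_0)\ge\eta/10$.} Take
\[
g(x)=U\bigl(x+\bar\eta(x)v_0,\,t-\hat\tau\bigr)-C_3\eta\rho-L^{1-3\beta}(t-\hat\tau-t_n)\le\Psi(x,t-\hat\tau).
\]
We have $|\nabla^i\bar\eta|\le C\eta\rho^{-i}$, and $r\le C\rho$ near the support of $\bar\eta$. By \eqref{arrival}, $g$ satisfies the derivative bounds in (a), and $P_0:\nabla^2g(x_0)=\partial_tU+O(\eta/\rho)$. Also $g(x_0)\ge-\hat\tau\partial_tU+L^{1-3\beta}\hat\tau$. Together these give \eqref{margin}.

\emph{Case 2: $r(y_0)<\eta/10$.} By \eqref{rlow}, $|y_0|\ll\rho$, so $\bar\eta=\eta$ on $B(x_0,\sigma)$.

Suppose first that $U=t-u$. Then $y_0$ minimizes $u$ on the closed ball of radius $\eta$ around $x_0$. By \eqref{expansion}, $y_0\ne0$. So $y_0$ lies on the boundary of the ball, and the second-order condition gives $-1+2r(y_0)/\eta\ge0$. This contradicts $r(y_0)<\eta/10$.

Hence $U=u-t$. For $|y-y_0|\le5\hat\tau/\eta$ we have
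\[
u(y)\ge u(y_0)-\hat\tau/2-C\hat\tau^2/\eta^2\ge u(y_0)-\hat\tau .
\]
Thus $\Psi(\cdot,t-\hat\tau)\ge0$ at the points of $B(x_0,\sigma)$ within distance $\eta+5\hat\tau/\eta$ of $y_0$. Choose $x_1$ with $|x_1-x_0|=\eta/2$ and $|x_1-y_0|\le\eta/2$, and take
\[
g(x)=\tfrac12\bigl(\eta/2+5\hat\tau/\eta\bigr)^2-\tfrac12|x-x_1|^2 .
\]
Then $r_0=\eta/2$ and $\mu\ge\frac52\hat\tau-2\hat\tau$, so \eqref{margin} holds.
\end{proof}

\subsection{Combined stability estimate}

Let $a_0=0$. After a regular step put $a_{n+1}=a_n+C_2L\eps$. After the $j$th singular step put $a_{n+1}=\rho_j^2L^{-2\beta}$. We set $r_*=\infty$ for the empty surface.

\begin{proposition}[Stability]\label{prop:stab}
Let $\beta\ge16$ be as in Lemma~\ref{lem:blend}. The algorithm is well defined. If $j$ singular steps precede $t_n$, then $t_n$ is a regular time, exactly $j$ singular times precede it, and
\begin{equation}\label{ind}
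\Gamma^n\text{ is $a_n$-close at }t_n,\qquad a_n\le\rho_j^2L^{-\beta},\qquad r_*(t_n)\ge\rho_j .
\end{equation}
There are at most $CL^8$ steps, each with at most $CL^7$ centres.
\end{proposition}

\begin{proof}
The assertions hold for $n=0$. Assume them up to level $n$, with $\Gamma^n\neq\emptyset$, and let $\rho=\rho_{j+1}$. Note that $a_n\le\rho^2L^{-5\beta}$. In particular, the sequence $(a_n)$ increases, and $a_{n+1}\ge a_n+C_2L\eps$.

(a) \emph{Position of the steps.} A regular step has $\Delta_n\simeq r_*(t_n)^2L^{-5}$. It therefore contains no singular time, and $r_*$ changes at most by a factor $2$. If $s_n>\rho$, then $r_*(t_{n+1})\ge cL\rho$. Otherwise $t_n$ lies within $1/L$ of the end of the $j$th singular step. In that case $\frac12\rho_j^2L^6\le t_{n+1}-T_j\le2/L$, and \eqref{rtime} gives $r_*(t_{n+1})\ge c\rho_jL^2$.

In a singular step we have $r_*(t_n)\le CL\rho$. By \eqref{rtime}, $t_n$ is within $C\rho^2L^4$ of a singular time. Because of the waiting time $1/L$, this time is $T=T_{j+1}$. The preceding step was then regular with $s_{n-1}>\rho$. Using \eqref{rtime} once more, we find
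\begin{equation}\label{singpos}
r_*(t_n)\simeq L\rho,\qquad 0<T-t_n\le C\rho^2L^4,\qquad t_{n+1}-T\ge\tfrac12\rho^2L^6,\qquad r_*(t_{n+1})\ge c\rho L^2 .
\end{equation}
This proves the assertions on $t_{n+1}$ and $r_*(t_{n+1})$.

(b) \emph{Counting.} By \eqref{rtime} and $r_*(t_n)^2\ge\eps$, a regular step has length at least
\[
cL^{-7}\bigl(\dist(t_n,\{T_1,\dots,T_J\})+\eps\bigr).
\]
So there are at most $CL^8$ steps. The regular steps together add at most $L^{10}\eps$ to $a_n$, which proves the bound for $a_{n+1}$ in \eqref{ind}.

Let $D(y)$ be the distance from $y$ to the finite set of singular locations. By \eqref{rlow} and \eqref{ind}, $s(y)\ge cL^{-2}(D(y)+\eps)$. The balls $B(y,s(y)/100)$ are disjoint. Hence each dyadic range of $D+\eps$ contains at most $CL^6$ centres, and there are at most $CL^7$ in total.

(c) \emph{Active centres.} By (a), consecutive steps satisfy $\Delta_{l-1}\le CL^7\Delta_l$. The worst case is the step after a singular step. If $l\ge1$ in step (3), then the minimality of $l$ gives
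\[
s^2L^{-2}<t_{n+1}-t_l+\Delta_{l-1}\le CL^7(t_{n+1}-t_l).
\]
If $l=0$, then $t_{n+1}\ge\Delta_0\ge cL^{-5}$. In both cases $\theta\ge L^{-10}$. Lemma~\ref{lem:patch} shows that all patches from step (3) are $a_{n+1}$-accurate at $t_{n+1}$. In a singular step, (P1) holds with the larger value $a_{n+1}$, because active centres have $r\ge c\rho L^5$.

In a regular step, the points of the exact surface move by at most $C\Delta_n/r\ll s$. Also $|e^n|\le Ca_n/r\ll s$. So the balls $B(y,s/8)$ cover $\Gamma(t_{n+1})$, and Lemma~\ref{lem:blend} completes the induction step.

(d) \emph{Singular steps.} An inactive centre has $s<\rho L^4$. By \eqref{rlow}, it lies within $C\rho L^6$ of a point $x_*$ such that $(x_*,T)$ is singular. Conversely, by \eqref{singpos} and \eqref{expansion}, each such $x_*$ has points of $\Gamma(t_n)$ within distance $C\rho L^2$. There $r\le C\rho L^2$, so there is an inactive centre nearby. Thus $G$ contains the balls $B(x_*,\frac12\rho L^7)$ and lies in the union of the balls $B(x_*,2\rho L^7)$.

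Let $d$ be the signed distance to $\Gamma(t_{n+1})$, positive inside and truncated at $\pm10\rho$. Near $x_*$, a point with $|U(\cdot,t_{n+1})|\le\rho^2$ has $|u-T|\ge c\rho^2L^6$, and hence $r\ge c\rho L^2$ by \eqref{rlow}. By Lemma~\ref{lem:vote}, the final labels are therefore correct at all lattice points whose distance from $\Gamma(t_{n+1})$ exceeds $\rho L^{7-3\beta}$. This surface has tangent balls of radius $c\rho L^2$ on both sides. It follows that
\[
|\tilde d-d|\le C\rho L^{7-3\beta}\quad\text{within distance $\rho$ of }G .
\]

On the cubes of step (4) we have $|d|\le2\rho$, $c\rho L^2\le r\le C\rho L^7$ and $|\nabla^id|\le C_ir^{1-i}$ for $i\ge1$. The Taylor polynomial of degree $2\beta$ approximates $d$ there with error $C\rho L^{-4\beta}$. Consequently
\[
|I_Q\tilde d-d|\le C\rho L^{8-3\beta}.
\]
This gives (P1) and (P2) with $\varphi^*=d$. Since $|F|\le C\rho L^7|d|$ on $Q$, the polynomial $I_Q\tilde d$ has the sign of $F$ wherever $|F|>\rho^2L^{16-3\beta}$. As $\beta\ge16$, (P3) holds with $a_{n+1}=\rho^2L^{-2\beta}$. There are at most $CL^{21}$ such patches.

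It remains to check the covering. Let $C_4$ be large. A point of $\Gamma(t_{n+1})$ with $r\ge C_4\rho L^5$ can be followed back to time $t_n$, and it moves by at most $C\rho L$. It is therefore covered by the ball $B(y,s/8)$ of an active centre. By \eqref{rlow}, every other point of $\Gamma(t_{n+1})$ lies within $C\rho L^6$ of some $x_*$. It is then within $\sqrt3\rho/20<\rho/8$ of a centre from step (4). Lemma~\ref{lem:blend} completes the induction.
\end{proof}

\subsection{Error bounds of Theorem~\ref{thm:fem}}

By Proposition~\ref{prop:stab}, the algorithm terminates after its $J$th singular step. Since $|e^n|\le Ca_n/r$ and $r^{-1}\simeq1+|H|$, we obtain \eqref{mainerr} with $\delta=\rho_J^2L^6$. Part (b) follows from \eqref{singpos}.

For small $\eps$, a fixed regular time $t\in(0,T_J)$ lies in a regular step $[t_n,t_{n+1}]$ that is preceded by a regular step. As $\Delta_{n-1}+\Delta_n\le Cs_n^2L^{-3}$, the output at $t$ uses levels $l\le n-1$. So $t-t_l\ge\Delta_l$, and part (c) of the preceding proof applies with $t$ in place of $t_{n+1}$. This completes (a).

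For (c), let $I_n=\int_{\Gamma(t_n)}r^{-2}$. The area of a normal graph satisfies
\[
\bigl||\Gamma^n|-|\Gamma(t_n)|\bigr|\le C\int_{\Gamma(t_n)}\Bigl(\frac{|e^n|}{r}+|\nabla_\Gamma e^n|^2\Bigr)\le Ca_nI_n ,
\]
where we integrated by parts in the last term and used \eqref{close}. On the other hand, the exact area is nonincreasing, and at regular times it decreases with the rate $\int H^2$. This rate is comparable to $\int r^{-2}$, because the area is bounded and $\int H^2\ge16\pi$ for a nonempty closed surface. Moreover, $\int r^{-2}$ changes by a bounded factor within a time $c\,r_*^2$.

Let $j$ be the number of singular steps before $t_{n+1}$. At both ends of the step we have $r_*\ge\rho_j$, and $\Delta_n\ge c\rho_j^2L^{-5}$. Hence
\[
|\Gamma(t_n)|-|\Gamma(t_{n+1})|\ge c\rho_j^2L^{-5}(I_n+I_{n+1}).
\]
Since $a_n\le a_{n+1}\le\rho_j^2L^{-\beta}$, this exceeds the two area errors, which proves (c).

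For (d), Proposition~\ref{prop:stab} bounds the number of local problems by $CL^{15}$. Each surface is described by at most $L^{22}$ polynomials of degree $p$. Evaluating it at one finite element node, together with a fixed number of derivatives, therefore costs a power of $L$. The same holds for sampling it, choosing the centres and interpolating. In step (4), all lengths are $\rho$ times powers of $L$. The initial labels are given by the sign of $\Phi$ near $\Gamma^n$, and elsewhere by the normal at the nearest point of a sufficiently fine sample. So step (4) costs $L^{O(\beta)}$ operations. This proves (d) and the theorem. \qed

\section{Proof of Theorem~\ref{thm:spec}}\label{sec:proof2}

We take $m=4$, so that $\beta$ is an absolute constant. In this section $L^{O(1)}$ denotes a power of $L$ with an absolute exponent. In view of Section~\ref{sec:proof1}, it suffices to achieve \eqref{solver} with $L^{O(1)}$ operations for the data that occur in the induction of Proposition~\ref{prop:stab}.

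\subsection{Regularity of the data}

Let $\Gamma^l$, $l\ge1$, be the blend with defining function $\Phi$. Markov's inequality, the bounds for $\chi$, and (P1) give
\[
|\partial^\alpha\Phi|\le r^{1-|\alpha|}\bigl(L^{O(1)}\bigr)^{|\alpha|+1}(\alpha!)^2\quad\text{for all multi-indices }\alpha .
\]
On $\Gamma^l$ we have $|\nabla\Phi|\ge\frac12$ by the proof of Lemma~\ref{lem:blend}. In the coordinates of step (3), this gradient is almost vertical.

Around a point of $\Gamma^l$, choose the unit of length $r/L^{O(1)}$ and normalize the gradient. Then $\Phi$ is close to a linear function and satisfies uniform Gevrey bounds of order $2$. By the implicit function theorem in Gevrey classes \cite{Kom}, the graph function satisfies uniform bounds of the same order. Scaling back, we obtain
\[
|\partial^\alpha f_0|\le\bigl(L^{O(1)}\bigr)^{|\alpha|+1}(\alpha!)^2 .
\]
For $l=0$ the same bound follows from the analyticity of $\Gamma^0$.

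The Fourier coefficients of $f_0$ are thus bounded by $L^{O(1)}\exp(-|\kappa|^{1/2}/L^{O(1)})$. Trigonometric interpolation yields a function $g_0$ with frequencies $|\kappa|\le M=L^{O(1)}$ such that
\[
\|g_0-f_0\|_{L^\infty}+\|g_0-f_0\|_{1,0}\le\eps .
\]
In particular, $\|g_0\|_{1,1/M}\le CL^{-1/2}$.

\subsection{The spectral solver}

Let $d=\lceil L^2\rceil$ and $M_1=dM$. Let $\Pi$ be the projection onto the frequencies $|\kappa|\le M_1$, and let $\mathcal N_d$ be the series \eqref{series} truncated after $d$ terms. Consider the polynomial system of ordinary differential equations
\begin{equation}\label{galerkin}
\partial_tg=\Delta g+\Pi\,\mathcal N_d(g),\qquad g(0)=g_0 .
\end{equation}
The solver integrates \eqref{galerkin} up to time $\theta$ by the Taylor method of order $d$, with $O(M_1^2)$ steps of length at most $cM_1^{-2}$. Each step consists of multiplications of polynomials in $e^{\pm i\xi_1}$, $e^{\pm i\xi_2}$ and $t$. Their number and their degrees are $L^{O(1)}$, so the work is $L^{O(1)}$.

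\subsection{Error bound}

Estimate \eqref{wiener} also holds for $\Pi\,\mathcal N_d$. Hence $\|g\|_{1,1/M}$ does not increase along solutions of \eqref{galerkin} as long as it is at most $\alpha_0$. Such solutions satisfy \eqref{local} up to a defect whose maximum norm is at most
\[
\|(I-\Pi)\mathcal N_d(g)\|_{0,0}+\|\mathcal N(g)-\mathcal N_d(g)\|_{0,0}\le CM_1e^{-d}.
\]

For complex $g$ with $\|g\|_{1,1/M}\le\alpha_0$, the right-hand side of \eqref{galerkin} is bounded by $CM_1^2$ in $\|\cdot\|_{0,1/M}+\|\cdot\|_{1,1/M}$. It does not depend on the mean of $g$. Solutions that start with $\|g\|_{1,1/M}\le\alpha_0/2$ are therefore holomorphic in time on discs of radius $\simeq M_1^{-2}$. For small $c$, each Taylor step thus has a local error of at most $C2^{-d}$ in this norm. By induction, the computed values keep the bound $\alpha_0/2$.

By the comparison principle for \eqref{local}, initial errors, local errors and defects add up in the maximum norm. The total error is at most
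\[
\eps+CM_1^2\,2^{-d}+CM_1e^{-d}\le L\eps .
\]
This is \eqref{solver}. Since $\delta\le\eps^{1/2}$ for small $\eps$, the last assertion of Theorem~\ref{thm:spec} follows as well. \qed

\end{document}
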